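\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}

\title{The Oka property in families of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We construct a smooth projective family of threefolds whose Oka locus is a dense $G_\delta$ set of measure zero. The fibres are abelian threefolds blown up along disjoint smooth curves, and almost none of them is dominable by $\C^3$. Such families were previously known in dimension at least 1000. We also show that in a family of projective surfaces either every fibre is Oka or none is, so three is the least possible dimension.
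\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
A complex manifold $Y$ is Oka if every holomorphic map to $Y$ from a neighbourhood of a compact convex set in $\C^k$ can be approximated on that set by entire maps. The standard reference is \cite{Forstneric-book}. An Oka manifold of dimension $n$ is in particular {\it dominable}: it receives a holomorphic map from $\C^n$ that has rank $n$ somewhere. We are concerned with the extent to which these properties of a compact manifold survive deformation.

Let $\pi:X\to B$ be a proper holomorphic submersion with fibres $X_t$. Its {\it Oka locus} $O_\pi$ is the set of $t\in B$ such that $X_t$ is Oka. L\'arusson proved that $O_\pi$ is always $G_\delta$ (\cite{Larusson}, Corollary 8). Forstneri\v c and L\'arusson showed, using non-K\"ahler surfaces, that it need not be closed, and asked whether it is open \cite{Forstneric-Larusson}. Very recently, Wu and Zhou gave a negative answer: for every $n\geq 1000$, there is a smooth projective family of $n$-folds whose Oka locus is dense and has measure zero (\cite{Wu-Zhou}, Theorem 1.1).

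We determine exactly the dimensions in which this can happen for projective manifolds. Our main result is that {\it for every $n\geq 3$ there is a smooth projective family of $n$-folds whose Oka locus is dense, although almost no fibre is dominable} (Theorem \ref{t:main}). So already for threefolds, the Oka locus need not be open, closed, or even $F_\sigma$ (Corollary \ref{c:disc}), and the Oka property can be lost by blowing up a smooth curve (Corollary \ref{c:blowup}). On the other hand, we deduce from known results that the Oka property is constant in families of projective surfaces (Theorem \ref{t:surfaces}).

Our fibres are blow-ups of abelian varieties, as in \cite{Wu-Zhou} and in earlier work of Winkelmann on Brody curves \cite{Winkelmann}. A map that lifts to the blow-up cannot cross the centre transversely. If every long holomorphic disc passes close to the centre, then such a map must be narrow in all other directions wherever its derivative is large. Wu and Zhou estimate how close affine discs come to random translates of a centre, by Fourier analysis and a union bound. Section 3 follows their scheme, which is related to the construction of dense forests from lattices \cite{ASW}. They conclude by bounding Jacobians of order at least 402.

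Two new things are needed in dimension three. First, we treat curved discs and obtain an essentially sharp estimate: a disc of radius $\ell$ passes within about $\ell^{-1/2}$ of the centre, and closer if it bends (Proposition \ref{p:incidence}). The exponent $1/2$ cannot be improved, because a complex line through a period wraps up into a cylinder. It is also exactly critical, since a tube of dimensions $\ell\times\ell^{-1/2}\times\ell^{-1/2}$ has bounded volume. Thus the second, and main, new ingredient is a degeneracy theorem for entire maps that remains valid at, and slightly beyond, the critical exponent (Theorem \ref{t:thin}). Its proof uses limits of subharmonic functions in the manner of Eremenko and Sodin \cite{Eremenko-Sodin}, and the three-phase version \cite{CTV} of the monotonicity formula of Alt, Caffarelli, and Friedman \cite{ACF}. A similar critical case appears in Eremenko's problem on deficient points of curves in $\P^2$ \cite{Eremenko}.

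We do not determine which $G_\delta$ sets occur as Oka loci of proper families, nor whether the Oka property is open in families of nonprojective surfaces.

\section{Thin entire maps}

\noindent
Let $\B$ be the unit ball in $\C^3$ and $\D$ the unit disc. Exterior products are taken over $\C$, and linear maps carry the operator norm. For a holomorphic map $F$ from a domain in $\C^3$ to $\C^3$, write $J_F=\det dF$. A look at the singular values gives
\begin{equation}\label{e:singular}
|J_F|\leq|dF|^3,\qquad |J_F|^2\leq|\Lambda^2dF|^3,\qquad |J_F|\,|dF|\leq|\Lambda^2dF|^2.
\end{equation}
Let $H_F$ be the vector of coefficients of the cubic polynomial $e\mapsto\partial_eF\wedge\partial_e^2F$, $e\in\C^3$. It is holomorphic, and it measures how much $F$ bends lines. We freely use Hartogs' lemma and the compactness theorem for subharmonic functions, including the fact that convergence in $L^1_{\rm loc}$ implies convergence of gradients in $L^1_{\rm loc}$ (\cite{Hormander}, \S 3.2).

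\begin{definition}\label{d:thin}
Let $F:2\B\to\C^3$ be holomorphic with $\log|dF|\leq T$, where $T\geq1$. Put
\[ u=\tfrac1T\log^+|dF|,\qquad u_2=\tfrac1T\log^+|\Lambda^2dF|,\qquad u^*=\tfrac1T\log^+|H_F|. \]
The {\it excess} $\mathscr E_T(F)$ is the mean over $\B$ of
\[ (2u_2-u)^+ + \big(3u_2+\min(u,u^*)-2u\big)^+. \]
An entire map $f:\C^3\to\C^3$ is {\it $\eta$-thin} if there is $T_0$ such that $\mathscr E_T(f\circ\Phi)\leq\eta$ whenever $\Phi:2\B\to\C^3$ is holomorphic, $T\geq T_0$, and $\log|d(f\circ\Phi)|\leq T$.
\end{definition}

By \eqref{e:singular}, the mean of $\log^+|J_F|$ over $\B$ is at most $T\mathscr E_T(F)$.

\begin{theorem}\label{t:thin}
There is an absolute constant $\eta_0>0$ such that the Jacobian of every $\eta_0$-thin entire map vanishes identically.
\end{theorem}

The proof rests on the following description of the limiting case.

\begin{lemma}\label{l:limit}
Let $F_n:2\B\to\C^3$ be holomorphic with $\log|dF_n|\leq T_n\to\infty$. Suppose that $\mathscr E_{T_n}(F_n)\to0$, and that
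\[ T_n^{-1}\log|J_{F_n}|\to0,\qquad T_n^{-1}\log^+|dF_n|\to u\qquad\text{in }L^1(\B), \]
with $u$ plurisubharmonic. Then $u$ is pluriharmonic on $\B$.
\end{lemma}

\begin{proof}
We may assume that $T_n^{-1}\log^+|\Lambda^2dF_n|\to u_2$ and $T_n^{-1}\log^+|H_{F_n}|\to u^*$ in $L^1(\B)$. By \eqref{e:singular}, we can replace $\log^+$ by $\log$ in the limits defining $u$ and $u_2$, and $u\leq2u_2$. As the excess tends to zero, we get $u_2=u/2$, and $u^*\leq u/2$ almost everywhere on $\{u>0\}$.

The mean of $\log(|M|/|Me|)$ over unit vectors $e$ is bounded independently of the matrix $M\neq0$. So along a subsequence, $T_n^{-1}\log|\partial_eF_n|\to u$ in $L^1(\B)$ for almost every $e$. Fix such an $e$. It suffices to show that $u$ is harmonic on the intersection $\Omega$ of $\B$ with almost every complex line parallel to $e$. We view $\Omega$ as a disc in $\C$, and write $M_n=dF_n|\Omega$ and $\xi_n=M_ne$. Note that $|\xi_n\wedge\xi_n'|\leq C|H_{F_n}|$. By Fubini's theorem, we may assume that all the above limits and relations hold on $\Omega$. Let $\mu=\Delta u$ be the Riesz measure of $u|\Omega$. Since $0\leq u\leq1$, we have $u\in W^{1,2}_{\rm loc}(\Omega)$.

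\smallskip\noindent
{\it Step 1.} After passing to a subsequence, almost every horizontal or vertical line in $\Omega$ has the following properties. On it, $T_n^{-1}\log|\xi_n|$ and $T_n^{-1}\log^+|H_{F_n}|$ converge locally uniformly. The limits are locally absolutely continuous and equal $u$ and $u^*$ almost everywhere. The second limit is at most half the first wherever the first is positive. We call such lines, their compact segments, and their points {\it good}, and at good points we let $u$ denote the pointwise limit.

Let $\operatorname{dist}$ be the chordal metric on $\P^2$. For good points $x,y$, put
\[ t(x,y)=\min\Big\{u(x),\,u(y),\,\liminf_{n\to\infty}\frac2{3T_n}\log\frac1{\operatorname{dist}([\xi_n(x)],[\xi_n(y)])}\Big\}\geq0. \]
The triangle inequality gives
\begin{equation}\label{e:ultra}
t(x,z)\geq\min\{t(x,y),t(y,z)\}.
\end{equation}
The map $[\xi_n]$ has speed $|\xi_n\wedge\xi_n'|/|\xi_n|^2$, and $u^*-2u\leq-\frac32u$ at good points where $u>0$. Hence
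\begin{equation}\label{e:path}
t(x,y)>s\quad\text{if $x,y$ lie in a good segment on which $u>s$.}
\end{equation}

We claim that for all good points $a,b$ and all discs $D(z_0,2r)\Subset\Omega$,
\begin{equation}\label{e:mass}
\mu(D(z_0,r))\leq C\operatorname*{ess\,sup}_{D(z_0,2r)}\big(u-\max\{t(a,\cdot),t(b,\cdot)\}\big).
\end{equation}
Take a linear form $k_n$ of norm 1 that annihilates $\xi_n(a)$ and $\xi_n(b)$. Splitting each vector in the image of $M_n$ into components along and orthogonal to $\xi_n$, we see that
\[ \frac{|\det M_n|}{|\Lambda^2M_n|}\leq|k_nM_n|\leq|M_n|\operatorname{dist}([\xi_n],[\xi_n(a)])+\frac{|\Lambda^2M_n|}{|\xi_n|}, \]
and likewise with $b$ in place of $a$. So a subsequence of $T_n^{-1}\log|k_nM_n|$ converges to a subharmonic function $\psi$ with
\[ 0\leq\psi+\tfrac12u\leq\tfrac32\big(u-\max\{t(a,\cdot),t(b,\cdot)\}\big) \]
almost everywhere. As $\Delta(\psi+\frac12u)\geq\frac12\mu$, testing with a cut-off function gives \eqref{e:mass}.

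\smallskip\noindent
{\it Step 2.} We show that $\mu(D(z_0,r))\leq Cr^{3/2}$ for small $r$, uniformly for $z_0$ in a compact subset of $\Omega$. Let $D=D(z_0,2r)$ and $\delta>0$. Call good points $x,y\in D$ {\it separated} if
\[ t(x,y)\leq\min\{u(x),u(y)\}-\delta. \]
Suppose that $x_1,x_2,x_3$ are pairwise separated. Put $s_i=u(x_i)-\delta$. Let $\phi_i=u-s_i$ where $t(x_i,\cdot)>s_i$, and $\phi_i=0$ elsewhere. Then $\phi_i\geq0$, and $\phi_i\phi_j=0$ for $i\neq j$ by \eqref{e:ultra}.

By \eqref{e:ultra} and \eqref{e:path}, on each good line the set $\{\phi_i>0\}$ is a union of components of $\{u>s_i\}$. Hence $\phi_i\in W^{1,2}_{\rm loc}$, with $\nabla\phi_i=\nabla u$ on $\{\phi_i>0\}$ and $\nabla\phi_i=0$ elsewhere. Test $\Delta u\geq0$ with $\chi\min(1,\phi_i/\epsilon)$, where $\chi\geq0$ is a test function, and let $\epsilon\to0$. We get $\int\nabla\phi_i\cdot\nabla\chi\leq0$, so $\phi_i$ is subharmonic. Moving from $x_i$ a short way along a good line, and then along the good lines perpendicular to it, we see that $\operatorname{ess\,sup}_D\phi_i\geq\delta$.

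Let $E_i(\rho)=\int_{D(z_0,\rho)}|\nabla\phi_i|^2$. For almost every $\rho>2r$, the functions $\phi_i$ are absolutely continuous on the circle $|z-z_0|=\rho$. By the maximum principle, they are positive on nonempty disjoint subsets of it, say of angular measures $\theta_i$. Subharmonicity and Wirtinger's inequality give
\[ E_i(\rho)\leq\int_{|z-z_0|=\rho}\phi_i\,\partial_\rho\phi_i\,ds\leq\frac{\rho\theta_i}{2\pi}E_i'(\rho). \]
Since $\sum1/\theta_i\geq9/(2\pi)$, the function $\rho^{-9}E_1E_2E_3$ is nondecreasing, so
\[ E_1(4r)E_2(4r)E_3(4r)\leq Cr^9. \]
By the mean value inequality and Wirtinger's inequality,
\[ \delta^2\leq Cr^{-2}\int_{3r<|z-z_0|<4r}\phi_i^2\leq CE_i(4r). \]
Therefore $\delta\leq C_1r^{3/2}$ for a constant $C_1$.

Now take $\delta=2C_1r^{3/2}$, so that no three points are pairwise separated. Choose $a$ to maximise $u$ to within $\delta$ among the good points of $D$. Choose $b$ to maximise $u$ to within $\delta$ among the points separated from $a$, or let $b=a$ if there are none. If a good point $z\in D$ is not separated from $a$, then $t(a,z)\geq u(z)-2\delta$. Otherwise it is not separated from $b$, and $t(b,z)\geq u(z)-2\delta$. By \eqref{e:mass}, $\mu(D(z_0,r))\leq Cr^{3/2}$.

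\smallskip\noindent
{\it Step 3.} By Step 2, the Cauchy transform of $\mu$ on a smaller disc is continuous, so $u$ is of class $C^1$. Let $z_0$ be a point at which $du\neq0$, say $\partial u/\partial x>0$. Take a good vertical line slightly to the right of $z_0$, and let $a$ be its point at the height of $z_0$. Then $u(a)>u(z_0)$. Almost every $z$ near $z_0$ is joined to $a$ by a good horizontal segment followed by a good vertical segment, and $u\geq u(z)$ on both. Hence $t(a,z)=u(z)$, and \eqref{e:mass} shows that $\mu=0$ near $z_0$.

Thus the continuous function $\partial u/\partial z$ is holomorphic wherever it is nonzero. By Rad\'o's theorem it is holomorphic, so $u$ is harmonic on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:thin}]
Write $A_hg(x)$ for the mean of a function $g$ over the ball of radius $h$ about $x$. Let $c$ be the proportion of the volume of $\B$ on which $\Re z_1>1/2$. Put $L=2/c$ and $\epsilon=3^{-8}L^{-44}$. There is $\delta>0$ such that, for $F$ and $T$ as in Definition \ref{d:thin} with $T\geq1/\delta$ and $\mathscr E_T(F)\leq\delta$,
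\begin{equation}\label{e:local}
(A_1-A_{1/4})\log^+|dF|\,(0)\leq\epsilon T+\delta^{-1}A_1\big|\log|J_F|\big|\,(0).
\end{equation}
Indeed, the left side is at most $T$, so a sequence of counterexamples with $\delta\to0$ would have a subsequence satisfying the hypotheses of Lemma \ref{l:limit}. Along it, the left side would be $o(T)$, which is absurd. We take $\eta_0=\epsilon\delta$.

Suppose that $f$ is $\eta_0$-thin and $J_f\not\equiv0$. Let $U=\log^+|df|$, and let $\bar U(r)$ be the mean of $U$ over the sphere $|x|=r$. It is continuous and nondecreasing in $r$. Precomposition with an entire map preserves thinness. We may therefore assume that $J_f(0)\neq0$ and that $\bar U(r)\geq e^r$ for large $r$. For the latter, precompose with $(\varphi(z_1),z_2,z_3)$, where $\varphi(0)=0$, $\varphi'(0)=1$, and $\varphi'$ has sufficiently many zeros, and use Jensen's formula and $\log|J_f|\leq3U$.

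For $x\in\C^3$ and $h>0$, we apply \eqref{e:local} to $F(y)=f(x+hy)$ with
\[ T=3^6A_{3h}U(x)+|\log h|+T_0+1/\delta. \]
This $T$ is admissible because $U$ is subharmonic and nonnegative. Since
\[ A_1\big|\log|J_F|\big|\,(0)\leq2\eta_0T-A_h\log|J_f|\,(x)-3\log h, \]
we obtain
\[ A_hU(x)-A_{h/4}U(x)\leq3\epsilon T-\delta^{-1}A_h\log|J_f|\,(x)+O(|\log h|). \]
Average over $|x|=r$. The average of $A_h\log|J_f|$ is at least $\log|J_f(0)|$, so
\begin{equation}\label{e:growth}
c\,\bar U(r+h/2)-\bar U(r+h/4)\leq3^7\epsilon\,\bar U(r+3h)+O(1+|\log h|),
\end{equation}
uniformly in $r\geq0$ and $h>0$.

For large $j$, choose $r_j$ with $\bar U(r_j)=L^j$. Then $r_j\to\infty$ and $r_j=O(j)$. Put $D_i=r_{22(i+1)}-r_{22i}$. There are arbitrarily large $i$ with
\[ D_i\leq r_{22i}\qquad\text{and}\qquad D_{i+1}\geq\max(D_i/2,2^{-i}). \]
Indeed, the first inequality holds infinitely often since $r_j=O(j)$. If it holds for a large $i$ and the second fails, then the first holds for $i+1$. If this continued forever, $\sum D_i$ would converge.

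Take such an $i$, and choose $j$ with $22i\leq j<22(i+1)$ and $r_{j+1}-r_j\leq D_i/22$. Define $h$ by $h/4=\max(D_i,2^{-i})/22$, and let $r=r_j-h/4\geq0$. Then $r+h/2\geq r_{j+1}$, $r+3h\leq r_{22(i+2)}$, and $|\log h|=O(j)$. So \eqref{e:growth} gives
\[ L^j\leq3^7\epsilon L^{j+44}+O(j)=L^j/3+O(j), \]
which is false for large $j$.
\end{proof}

\section{Discs in an abelian threefold}

\noindent
For $\tau$ in the Siegel space $\mathfrak H_3$ of symmetric $3\times3$ matrices with positive definite imaginary part, let $\Lambda=\Z^3+\tau\Z^3$ and $A_\tau=\C^3/\Lambda$. Let $\Gamma$ be the dual lattice, consisting of the complex linear forms $k$ with $\Re k(\Lambda)\subset\Z$. We write $[x_1,\dots,x_r]$ for the $r$-dimensional volume of the real parallelepiped spanned by $x_1,\dots,x_r$. The notation $a\lesssim b$ means $a=O(b)$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

\begin{definition}\label{d:dioph}
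We call $\tau$ {\it Diophantine} if for every $\delta>0$,
\[ |x_1\wedge x_2|\gtrsim[x_1,x_2]^{-1/2-\delta},\qquad |x_1\wedge x_2\wedge x_3|\gtrsim[x_1,x_2,x_3]^{-2-\delta} \]
for all $\R$-linearly independent vectors $x_j\in\Lambda$.
\end{definition}

The principal polarisation gives a conjugate-linear isomorphism taking $\Lambda$ onto $\Gamma$, so the same inequalities then hold in $\Gamma$.

\begin{lemma}\label{l:dioph}
Almost every $\tau\in\mathfrak H_3$ is Diophantine.
\end{lemma}

\begin{proof}
Let $r\in\{2,3\}$, and let $P\subset\R^3\times\R^3$ be an $r$-plane with orthonormal basis $(p_j,q_j)$. Put $y_j=p_j+\tau q_j$ and $w_P(\tau)=y_1\wedge\dots\wedge y_r$.

Suppose that $w_P(\tau)=0$. Being independent over $\R$, the $y_j$ span a complex space of dimension $r-1$. After renumbering, $\sum c_jy_j=0$ with $c_1=1$. The vector $q=\sum c_jq_j$ is nonzero, for otherwise $\sum c_j(p_j,q_j)=0$. The derivative of $w_P$ in the direction $\dot\tau$ is $\dot\tau q\wedge y_2\wedge\dots\wedge y_r$, and $\dot\tau q$ is an arbitrary vector. So $dw_P$ has complex rank $4-r$ at $\tau$. By compactness, in a given compact subset of $\mathfrak H_3$ the set $\{|w_P|\leq\theta\}$ has measure $O(\theta^{2(4-r)})$, uniformly in $P$.

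The height of a rational plane $P$ is the covolume of $P\cap\Z^6$. There are $O(Y^6)$ rational $r$-planes of height at most $Y$ \cite{Schmidt}. By the Borel--Cantelli lemma, for almost every $\tau$ and every $\delta>0$, we have $|w_P(\tau)|\gtrsim Y^{-3/(4-r)-\delta}$ for all rational $P$, where $Y$ is the height of $P$. If $x_1,\dots,x_r\in\Lambda$ span the image of $P$, then $[x_1,\dots,x_r]\gtrsim Y$ and $|x_1\wedge\dots\wedge x_r|\asymp[x_1,\dots,x_r]\,|w_P(\tau)|$. The lemma follows.
\end{proof}

We recall three facts about the successive minima $\lambda_1\leq\dots\leq\lambda_6$ of a compact symmetric convex body with respect to $\Gamma$. Their product is comparable to the reciprocal of the volume of the body. The minima $\lambda_i^*$ of the polar body with respect to $\Lambda$ satisfy $\lambda_i^*\lambda_{7-i}\asymp1$ (\cite{Cassels}, Chapter VIII). If the lattice points in the body span a real space of dimension $r$, then their number is $O(1/(\lambda_1\cdots\lambda_r))$ \cite{Henk}.

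\begin{lemma}\label{l:count}
Let $\tau$ be Diophantine and $\delta>0$. Let $e_1,e_2,e_3$ be an orthonormal basis of $\C^3$, let $K\geq K_2\geq1\geq K_3>0$, and put $Q=K_2^2K_3$. If the set
\[ \mathscr R=\{k\in\Gamma:|k(e_1)|\leq K,\ |k(e_2)|\leq K_2,\ |k(e_3)|\leq K_3\} \]
spans a real space of dimension $r\geq3$, then
\[ \#\mathscr R\lesssim(K/K_3)^\delta K^2(Q^{1/3}+Q), \]
with a constant depending only on $\tau$ and $\delta$.
\end{lemma}

\begin{proof}
We use the successive minima of the polydisc defining $\mathscr R$. Its polar body is comparable to the polydisc with radii $1/K$, $1/K_2$, $1/K_3$.

Let $r=3$ and $p=\lambda_1\lambda_2\lambda_3\leq1$. Vectors realising the first three minima satisfy $|k_1\wedge k_2\wedge k_3|\lesssim pKK_2K_3$ and $[k_1,k_2,k_3]\lesssim pK^2K_2\leq K^3$. Hence
\[ pKK_2K_3\gtrsim(pK^2K_2)^{-2}K^{-3\delta}, \]
so $\#\mathscr R\lesssim1/p\lesssim K^{2+\delta}Q^{1/3}$.

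Let $r=4$ and $p=\lambda_1^*\lambda_2^*\lesssim1$. Vectors realising these two minima satisfy $|x_1\wedge x_2|\lesssim p/(K_2K_3)$ and $[x_1,x_2]\lesssim p/K_3^2$. Hence $p^{3/2}\gtrsim K_2K_3^{2+\delta}$, so
\[ \#\mathscr R\lesssim(KK_2K_3)^2/p\lesssim K^2Q^{2/3}K_3^{-\delta}. \]

If $r=5$, then $\#\mathscr R\lesssim(KK_2K_3)^2/\lambda_1^*\lesssim K^2Q$, because $\lambda_1^*\gtrsim K_3$. If $r=6$, then $\#\mathscr R\lesssim(KK_2K_3)^2\leq K^2Q$.
\end{proof}

Fix a smooth probability density $\chi$ supported in $\frac12\D$. For a holomorphic function $P$ on $\D$, put $I(P)=\int\chi\,e^{2\pi i\Re P}$.

\begin{lemma}\label{l:oscillatory}
Fix an integer $d\geq1$ and $\sigma>0$. For large $\ell$ and every polynomial $P$ of degree at most $d$,
\[ |I(P)|^2\lesssim\ell^{-3}+\log\ell\sum_t t^{-2}\area\{z\in\D:|P'(z)|\leq\ell^\sigma t,\ |P''(z)|\leq\ell^\sigma t^2\}, \]
where $t$ runs through the powers of $2$ in $[1,\ell^{3/4}]$.
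\end{lemma}

\begin{proof}
We may assume that $P$ is not constant. Let $\rho(z)$ be the minimum of 1 and the distance from $z$ to the zeros of $P'$. On the disc of radius $\rho(z)/4$ about $z$, we have $|P'|\asymp|P'(z)|$ and $|P^{(j+1)}|\lesssim|P'(z)|\rho(z)^{-j}$. Take a Whitney partition of unity subordinate to such discs and integrate by parts on each. For every $M$, this gives
\[ |I(P)|\lesssim\int_\D(1+\rho|P'|)^{-M}. \]
For large $M$, the points where $\rho|P'|>\ell^{\sigma/2}$ or $\rho\leq\ell^{-3/4}$ contribute $O(\ell^{-3/2})$. The remaining points are covered by the sets
\[ S_t=\{z\in\D:1/(2t)<\rho\leq1/t,\ \rho|P'|\leq\ell^{\sigma/2}\}. \]
On $S_t$ we have $|P'|\leq\ell^\sigma t$ and $|P''|\leq d|P'|/\rho\leq\ell^\sigma t^2$. Also, $\area S_t\lesssim t^{-2}$, so $(\area S_t)^2\lesssim t^{-2}\area S_t$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

Let $\tau_0$ be $i$ times the identity matrix. By Bertini's theorem, two general theta functions of order three cut out a smooth curve in $A_{\tau_0}$ transversely. Letting $\tau$ vary in these functions, we get a smooth family of curves $C_\tau\subset A_\tau$ for $\tau$ near $\tau_0$. By the Lefschetz theorem, $C_\tau$ is connected and no nonzero holomorphic 1-form on $A_\tau$ restricts to zero on it.

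\begin{lemma}\label{l:patch}
There is $c_0\in(0,\frac12]$ with the following property for all $\tau$ near $\tau_0$. Given orthonormal $v,w\in\C^3$ and a real $2$-plane $W$ of linear forms, there is a holomorphic immersion $\zeta:\D\to\C^3$ into the preimage of $C_\tau$ such that
\begin{enumerate}
\item[(i)] $|\det(v,w,\zeta')|\geq c_0|\zeta'|$;
\item[(ii)] $|I(k\zeta)|\leq c_0^{-1}|k|^{-1}$ if $|k(v)|\leq c_0|k|$;
\item[(iii)] $|I(k\zeta)|\leq c_0^{-1}|k|^{-4}$ if $k\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ be a local parametrisation of the preimage of $C_{\tau_0}$. The components of $\zeta'$ are linearly independent functions, so $\det(v,w,\zeta')$ and $\det(v,\zeta',\zeta'')$ have isolated zeros. The points at which some nonzero $k\in W$ annihilates $\zeta'$ form a closed nowhere dense set. This is clear if $W$ is a complex line. Otherwise, for a real basis $k_1,k_2$ of $W$, the nonconstant meromorphic function $k_1\zeta'/k_2\zeta'$ takes values in $\R\cup\{\infty\}$ at these points, with isolated exceptions.

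Restrict $\zeta$ to a closed disc avoiding all these points, and rescale. Then (i) holds for some $c_0$, and (iii) follows by integration by parts. If $|k(v)|/|k|$ is small, then $|k\zeta'|+|k\zeta''|\gtrsim|k|$. The critical points of $\Re k\zeta/|k|$ are then uniformly nondegenerate, and the method of stationary phase gives (ii). These estimates are stable under small changes of $v,w,W,\tau$, and the space of triples $(v,w,W)$ is compact.
\end{proof}

\begin{definition}\label{d:disc}
Fix $0<\eta\leq1/10$ and let $d=\lceil3/\eta\rceil$. An {\it $\ell$-disc} is a polynomial map $\gamma:\C\to\C^3$ of degree at most $d$ such that
\[ \ell\leq|\gamma'(0)|\leq2\ell\qquad\text{and}\qquad|\gamma'-\gamma'(0)|\leq c_0\ell/2\ \text{ on }\bar\D. \]
Its {\it direction} is $v=\gamma'(0)/|\gamma'(0)|$. We set
\[ m=\min\Big\{1,\max\big\{\ell^{-1/2},\ \ell^{-1}\min_{\bar\D}|\gamma'\wedge\gamma''|\big\}\Big\},\qquad\epsilon(\gamma)=\ell^{\eta-2/3}m^{-1/3}. \]
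\end{definition}

Thus $\epsilon(\gamma)\leq\ell^{\eta-1/2}$, and $\epsilon(\gamma)$ is smaller when $\gamma$ bends enough.

\begin{proposition}\label{p:incidence}
There are a ball $B$ about $\tau_0$ and vectors $b_1,\dots,b_N\in\C^3$ such that the curves $C_\tau+b_j$ are mutually disjoint for every $\tau\in B$, and the following holds for almost every $\tau\in B$. Let $Z_\tau$ be the union of these curves and $\tilde Z_\tau$ its preimage in $\C^3$. Let $\ell$ be a sufficiently large power of $2$, let $\gamma$ be an $\ell$-disc with direction $v$, and let $w\perp v$ be a unit vector. Then there are $z\in\frac12\bar\D$ and $x\in\tilde Z_\tau$ with
\[ |\gamma(z)-x|\leq2\epsilon(\gamma),\qquad|\det(v,w,\nu)|\geq c_0/2, \]
where $\nu$ is a unit tangent vector to $\tilde Z_\tau$ at $x$.
\end{proposition}

\begin{proof}
Put $\sigma=\eta/10$ and $\kappa=1/(50d)$. Fix a Diophantine $\tau$ near $\tau_0$, a large $\ell$, and a pair $(\gamma,w)$, and write $\epsilon=\epsilon(\gamma)$. Implied constants are independent of $\ell$, $\gamma$, and $w$.

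\smallskip\noindent
{\it Step 1.} The forms $k\in\Gamma$ with $|k|\leq\ell^{2\kappa}$ and $|k\gamma'(0)|\leq\ell^{1/2}$ lie in a real 2-plane $W$. Indeed, three independent ones would have $|k_1\wedge k_2\wedge k_3|\lesssim\ell^{4\kappa-1/2}$ and $[k_1,k_2,k_3]\leq\ell^{6\kappa}$, contrary to Definition \ref{d:dioph} with $\delta=1$.

Let $E$ be the set of $z\in\D$ such that $|k\gamma'(z)|\leq\ell^{1/4}$ for some $k\in\Gamma\setminus W$ with $|k|\leq\ell^{2\kappa}$. For such $z$ and $k$, we have $|k\gamma'(z)|\leq\ell^{-1/4}|k\gamma'(0)|$, so $z$ is within $O(\ell^{-1/(4d)})$ of a zero of $k\gamma'$. Hence
\begin{equation}\label{e:E}
\area E\lesssim\ell^{12\kappa-1/(2d)}\leq\ell^{-\kappa}.
\end{equation}

Choose $\zeta$ for $(v,w,W)$ by Lemma \ref{l:patch}. Let $\psi$ be a fixed smooth probability density supported in $\B$. Rescale it by $\epsilon$ and periodise it to get a function $\psi_\epsilon$ on $A_\tau$, normalised to have mean 1. For $b\in A_\tau$, put
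\[ \Psi(b)=\iint\psi_\epsilon(\gamma(z)-\zeta(s)-b)\,\chi(z)\chi(s). \]
If $\Psi(b)>0$, then $\gamma(\frac12\D)$ passes within $\epsilon$ of $\zeta(\D)+b+\Lambda$. The Fourier coefficient of $\Psi$ at $k\in\Gamma$ has modulus $|\hat\psi(\epsilon k)\,I(k\gamma)\,I(k\zeta)|$.

Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ comprises the frequencies in $W$. The function $\Psi_0$ is real and has mean 1. By (iii), it has a Lipschitz constant independent of all our choices, including $\tau$. So there is a fixed $r_0>0$ such that $\Psi_0\geq1/2$ on some ball of radius $r_0$.

\smallskip\noindent
{\it Step 2.} We show that
\begin{equation}\label{e:variance}
\|\Psi_1\|_{L^2}^2\lesssim\ell^{-\kappa}\log^3\ell.
\end{equation}
Let $K_*=\ell^\sigma/\epsilon\leq\ell^{2/3}$. The frequencies with $|k|>K_*$ contribute $O(\ell^{-1})$, by the rapid decay of $\hat\psi$. So do those with $|k(v)|>c_0|k|$, since for them $|k\gamma'|\gtrsim\ell|k|$ on $\D$, whence $|I(k\gamma)|\lesssim(\ell|k|)^{-4}$. By (ii) and Lemma \ref{l:oscillatory}, the other frequencies contribute at most a constant times
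\[ K_*^4\ell^{-3}+\log\ell\sum_{K,t}\int_\D\frac{\#(\mathscr R(z,K,t)\setminus W)}{K^2t^2}. \]
Here $K\in[1,2K_*]$ and $t\in[1,\ell^{3/4}]$ are powers of 2, and
\[ \mathscr R(z,K,t)=\{k\in\Gamma:|k|\leq K,\ |k\gamma'(z)|\leq\ell^\sigma t,\ |k\gamma''(z)|\leq\ell^\sigma t^2\}. \]
It suffices to show that each integral is $O(\ell^{-\kappa})$. Write $\mathscr R=\mathscr R(z,K,t)$.

First suppose that $\mathscr R$ spans a real space of dimension at least 3. Choose an orthonormal basis with $e_3$ along $\gamma'(z)$ and $\gamma''(z)=\alpha_2e_2+\alpha_3e_3$. Then $|\alpha_3|\lesssim\ell$, and $|k(e_3)|\leq K_3=2\ell^{\sigma-1}t\leq1$ for $k\in\mathscr R$. If $m=\ell^{-1/2}$, we take $K_2=K$ in Lemma \ref{l:count} and get
\[ Q/t^2\lesssim\ell^{\sigma-1}K_*^2=\ell^{3\sigma-2\eta}\leq\ell^{-\eta}. \]
If $m>\ell^{-1/2}$, then $|\alpha_2|\gtrsim m$, so we can take $K_2\asymp\min(K,\ell^\sigma t^2/m)$ and get
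\[ \frac Q{t^2}\lesssim\ell^{3\sigma}\min\Big(\frac{K^2}{\ell t},\frac{t^3}{\ell m^2}\Big)\leq\ell^{3\sigma}\Big(\frac{K^6}{\ell^4m^2}\Big)^{1/4}\lesssim\ell^{(9\sigma-3\eta)/2}\leq\ell^{-\eta}. \]
In both cases, Lemma \ref{l:count} with $\delta=\eta/24$ shows that the integrand is $O(\ell^{-\eta/4})$, and hence $O(\ell^{-\kappa})$.

Now suppose that the span has dimension at most 2. Then $\#\mathscr R\lesssim K^2$, so the integrand is bounded. It is $O(\ell^{-\kappa})$ unless
\[ t\leq\ell^\kappa,\qquad\#\mathscr R>K^2\ell^{-\kappa},\qquad\mathscr R\not\subset W. \]
Assume that these three conditions hold, and consider the successive minima of the convex body defining $\mathscr R$. The set $\mathscr R$ is spanned by one or two vectors $k_i\in\mathscr R$ with $|k_i|\leq\lambda_iK$, and $\prod\lambda_i\lesssim\ell^\kappa/K^2$. Nonzero vectors in $\Gamma$ have norm bounded below, so $|k_i|\lesssim\ell^\kappa$. One of the $k_i$ lies outside $W$, and $|k_i\gamma'(z)|\leq\ell^{\sigma+\kappa}\leq\ell^{1/4}$. Thus $z\in E$, and \eqref{e:E} completes the proof of \eqref{e:variance}.

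By Chebyshev's inequality, the set $\mathscr N(\gamma,w)=\{|\Psi_1|\geq1/2\}\subset A_\tau$ has Haar measure at most $\ell^{-\kappa/2}$ for large $\ell$.

\smallskip\noindent
{\it Step 3.} Let $N_0=\lceil(24d+26)/\kappa\rceil$. Choose $N$ and $b^0\in(\C^3)^N$ such that every ball of radius $r_0/2$ in $A_{\tau_0}$ contains at least $N_0$ of the points $b_j^0$ in its interior, and the curves $C_{\tau_0}+b_j^0$ are mutually disjoint. This is possible since $C_{\tau_0}-C_{\tau_0}$ is a proper subvariety. There are balls $B$ about $\tau_0$ and $B'$ about $b^0$ such that both properties, with $r_0$ in place of $r_0/2$, hold for all $(\tau,b)\in B\times B'$.

Fix a Diophantine $\tau\in B$. For each large power $\ell$ of 2, choose an $\ell^{-1}$-net in the set of pairs $(\gamma,w)$, taking $\gamma$ modulo $\Lambda$ and using the $C^2$ norm on $\bar\D$. It can be chosen with $O(\ell^{12d+12})$ elements. Let $b_1,\dots,b_N$ be independent and uniformly distributed in $A_\tau$. The probability that $N_0$ of them lie in $\mathscr N(\gamma,w)$ for some element of the net is
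\[ O(\ell^{12d+12-\kappa N_0/2})=O(\ell^{-1}). \]
By the Borel--Cantelli lemma, for almost every $b\in B'$ this happens for only finitely many $\ell$.

For such $b$, all large $\ell$, and each element of the net, some $b_j$ lies in the ball where $\Psi_0\geq1/2$ but not in $\mathscr N(\gamma,w)$. Then $\Psi(b_j)>0$. Together with (i), this gives the desired conclusion for elements of the net, with $\epsilon(\gamma)$ and $c_0$ in place of $2\epsilon(\gamma)$ and $c_0/2$. Passing from an arbitrary pair to a nearest element of the net changes $\gamma$, $v$, $w$, and $m$ by $O(\ell^{-1})$. Since $m\geq\ell^{-1/2}$ and $\epsilon(\gamma)\geq\ell^{-2/3}$, the conclusion holds for all pairs.

For each $\ell$, the conclusion is a closed condition on $(\tau,b)$. By Lemma \ref{l:dioph} and Fubini's theorem, there is $b\in B'$ that works for almost every $\tau\in B$.
\end{proof}

\section{The Oka property in a family of threefolds}

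\noindent
We can now state our main theorem.

\begin{theorem}\label{t:main}
For every $n\geq3$, there are a ball $B\subset\mathfrak H_3$ and a smooth projective family $\pi:X\to B$ of connected $n$-folds such that
\begin{enumerate}
\item[(a)] $X_\tau$ is Oka whenever the entries of $\tau$ lie in $\Q(i)$;
\item[(b)] for almost every $\tau\in B$, the fibre $X_\tau$ is not dominable.
\end{enumerate}
In particular, $O_\pi$ is a dense $G_\delta$ set of measure zero. When $n=3$, each fibre $X_\tau$ is the blow-up of $A_\tau$ along finitely many disjoint smooth curves.
\end{theorem}

We note two consequences before giving the proof.

\begin{corollary}\label{c:disc}
Let $P$ and $Q$ be disjoint countable subsets of $\D$. There is a smooth projective family of threefolds over $\D$ whose fibres over $P$ are Oka and whose fibres over $Q$ are not dominable. If $P$ and $Q$ are dense, then its Oka locus is not $F_\sigma$.
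\end{corollary}

\begin{proof}
List the points of $P\cup Q$ as $t_1,t_2,\dots$, and let $R$ be the radius of $B$ and $\tau_0$ its centre. The parameters in (a) and those in (b) are both dense in $B$. So we can successively choose symmetric matrices $c_j$ with $|c_j|<4^{-j}R$ such that the map
\[ \phi:\D\to B,\qquad\phi(t)=\tau_0+\sum_jc_j\prod_{i<j}(t-t_i), \]
takes $t_j$ to a parameter of the required kind. Pull $\pi$ back by $\phi$. The last assertion follows from Baire's theorem, since the Oka locus is $G_\delta$ and both it and its complement are dense.
\end{proof}

\begin{corollary}\label{c:blowup}
There is a projective Oka threefold whose blow-up along some smooth connected curve is not Oka.
\end{corollary}

\begin{proof}
Take $\tau$ as in (b). Starting from the Oka manifold $A_\tau$, blow up the curves one at a time until the Oka property fails.
\end{proof}

For (a), we use the following criterion of An, Du, Guo, Wang, and Xie (\cite{An}, Theorem 1.9, Lemma 2.1, and Proposition 2.2).

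\begin{theorem}\label{t:criterion}
Let $Y$ be a connected complex manifold of dimension $n$. Suppose that every point $x$ outside a proper closed analytic subset has a neighbourhood $V$ and holomorphic maps $h_1,\dots,h_n:V\times\C\to Y$ such that $h_j(y,0)=y$ and the vectors $\partial_th_j(x,0)$ span $T_xY$. Then $Y$ is Oka. Such maps exist at $x$ whenever some holomorphic map $\C^n\to Y$ takes $0$ to $x$ and has rank $n$ there.
\end{theorem}

For (b), we connect the two previous sections.

\begin{lemma}\label{l:lift}
Suppose that the conclusion of Proposition \ref{p:incidence} holds for $\tau$, and let $\varpi:X_\tau\to A_\tau$ be the blow-up along $Z_\tau$. If $g:\C^3\to X_\tau$ is holomorphic and $f:\C^3\to\C^3$ is a lifting of $\varpi\circ g$, then $f$ is $17\eta$-thin.
\end{lemma}

\begin{proof}
At a point of the exceptional divisor, the image of $d\varpi$ is a 2-plane containing the tangent line to $Z_\tau$. So no map that factors through $f$ meets $\tilde Z_\tau$ transversely at any point.

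Suppose that the lemma is false. Then there are maps $F_n=f\circ\Phi_n$ and numbers $T_n\to\infty$ as in Definition \ref{d:thin} with $\mathscr E_{T_n}(F_n)>17\eta$. We may assume that the three functions in that definition converge, in $L^1_{\rm loc}$ and almost everywhere, to plurisubharmonic functions, which we call $u$, $u_2$, $u^*$. They are uniformly bounded on $\B$, and $u\leq1$. For a contradiction, it suffices to show that
\begin{equation}\label{e:two}
2u_2\leq u+6\eta u,\qquad3u_2+\min(u,u^*)\leq2u+10\eta u
\end{equation}
at each point $p\in\B$ at which the three sequences converge to these limits. This is trivial if $u_2(p)=0$. So let $u_2(p)>0$, and hence $u(p)>0$. From now on we omit the index $n$, and $u,u_2,u^*$ stand for the values at $p$.

By Hartogs' lemma, on the ball of radius $1/T$ about $p$, the norms of $dF$ and $\Lambda^2dF$ are at most $e^{o(T)}$ times their norms at $p$. The same holds for $H_F$ if $u^*>0$. Put $\rho=e^{-\eta Tu}$. By the Cauchy estimates, on the ball of radius $4\rho$ about $p$, each of these functions differs from its value at $p$ by $o(1)$ times the norm of that value.

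Choose unit vectors $e,e'$ such that, at $p$,
\[ |\partial_eF|\gtrsim|dF|,\qquad|\partial_eF\wedge\partial_e^2F|\gtrsim|H_F|,\qquad|\partial_eF\wedge\partial_{e'}F|\gtrsim|\Lambda^2dF|, \]
with absolute constants. For $|z|,|y|\leq2$, put $G(z,y)=F(p+\rho ze+\rho ye')$. Let $\ell$ be the power of 2 with $\ell\leq|G_z(0)|<2\ell$. Write
\[ G_z(0)=|G_z(0)|\,v,\qquad G_z(0)\wedge G_y(0)=|G_z(0)|\,\beta\,v\wedge w, \]
with $v,w$ orthonormal and $\beta>0$. Then $\beta\lesssim\ell$, and
\[ T^{-1}\log\ell\to(1-\eta)u,\qquad T^{-1}\log\beta\to u_2-u-\eta u. \]
Let $\gamma$ be the Taylor polynomial of degree $d$ of $G(\cdot,0)$. Since $d\eta\geq3$, the remainder is $O(\ell^{-2})$ in $C^2(\bar\D)$. For large $n$, therefore, $\gamma$ is an $\ell$-disc with direction $v$, and
\begin{equation}\label{e:m}
\liminf T^{-1}\log m\geq\min\big\{0,\max\{-u/2,\ u^*-u-2\eta u\}\big\}.
\end{equation}
(When $u^*=0$, this only uses $m\geq\ell^{-1/2}$.) Write $\epsilon=\epsilon(\gamma)$. Proposition \ref{p:incidence} gives $z_0\in\frac12\bar\D$ and $x\in\tilde Z_\tau$ with $|G(z_0,0)-x|\leq3\epsilon$, such that $\tilde Z_\tau$ is uniformly transverse to the span of $v$ and $w$ at $x$.

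We claim that $\beta/\epsilon$ does not tend to infinity. Near $(z_0,0)$, use the coordinates
\[ t_1=\langle G-G(z_0,0),v\rangle,\qquad t_2=\beta y. \]
The map $(z,y)\mapsto(t_1/\ell,y)$ is $o(1)$-close in $C^1$ to an affine map whose linear part is bounded and has bounded inverse. So $(t_1,t_2)$ covers a ball of radius $\asymp\beta$ about the origin. On this ball,
\[ \partial_{t_1}G=v+o(1),\qquad\partial_{t_1}G\wedge\partial_{t_2}G=v\wedge w+o(1),\qquad\partial_{t_2}G\perp v, \]
so $\partial_{t_2}G=w+o(1)$. Let $\zeta$ parametrise $\tilde Z_\tau$ near $x$ as a graph over its tangent line. The map
\[ (t_1,t_2,s)\mapsto G(t_1,t_2)-\zeta(s) \]
has norm at most $3\epsilon$ at the origin. On any ball about the origin whose radius is $o(\min(1,\beta))$, its derivative is $o(1)$-close to the matrix $(v,w,-\nu)$, which has bounded inverse. If $\beta/\epsilon\to\infty$, then, as $\epsilon\to0$, the inverse function theorem yields a zero of this map. That is a transverse intersection of $G$ with $\tilde Z_\tau$, which is impossible. This proves the claim.

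Since $\epsilon^3=\ell^{3\eta-2}/m$, the claim and \eqref{e:m} give
\[ 3u_2\leq u+8\eta u-\min\big\{0,\max\{-u/2,\ u^*-u-2\eta u\}\big\}. \]
The minimum is at least $-u/2$, and also at least $\min(u,u^*)-u-2\eta u$. Both inequalities in \eqref{e:two} follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
First let $n=3$. Take $\eta=\min(1/10,\eta_0/17)$, with $\eta_0$ from Theorem \ref{t:thin}, and take $B$ and $Z_\tau$ from Proposition \ref{p:incidence}. The curves $Z_\tau$ form a submanifold of the total space of the family $(A_\tau)_{\tau\in B}$, proper and submersive over $B$. Blowing it up gives a smooth projective family $\pi:X\to B$ whose fibre $X_\tau$ is the blow-up of $A_\tau$ along $Z_\tau$.

For almost every $\tau$, Lemma \ref{l:lift} and Theorem \ref{t:thin} show that every holomorphic map $\C^3\to X_\tau$ is everywhere degenerate. This proves (b).

If the entries of $\tau$ lie in $\Q(i)$, then $\Lambda$ is commensurable with $\Z[i]^3$, so the coordinate axes project onto elliptic curves $E_1,E_2,E_3$ in $A_\tau$. Near a point outside the proper subvariety $\bigcup(Z_\tau+E_j)$, the translations along the $E_j$ take values in $A_\tau\setminus Z_\tau\subset X_\tau$. They provide the maps $h_j$ in Theorem \ref{t:criterion}, which proves (a). (Elliptic subgroups are also the source of the Oka fibres in \cite{Wu-Zhou}.) Finally, $O_\pi$ is $G_\delta$ by \cite{Larusson}.

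For $n>3$, multiply the family by a fixed abelian variety of dimension $n-3$. This preserves both (a) and (b).
\end{proof}

\section{Families of surfaces}

\noindent
A compact Riemann surface is Oka if and only if its genus is at most 1, so nothing like Theorem \ref{t:main} can happen for curves. We finish by ruling out projective surfaces. The argument combines Theorem \ref{t:criterion} with the classification of surfaces \cite{BHPV}, along the lines of the work of Buzzard and Lu on dominability \cite{Buzzard-Lu}.

\begin{theorem}\label{t:surfaces}
A smooth connected projective surface is Oka if and only if it is not of general type and its fundamental group is virtually solvable. Hence, in a family of such surfaces over a connected base, either every fibre is Oka or none is.
\end{theorem}

\begin{proof}
The second assertion follows from the first, since the fundamental group and the Kodaira dimension $\kappa$ of a surface are deformation invariants (\cite{BHPV}, \S VI.8). Let $S$ be a smooth connected projective surface. If $\kappa(S)=2$, then $S$ is not dominable \cite{Kobayashi-Ochiai}.

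We first observe that $S$ is Oka if it is covered by two different one-parameter algebraic families of irreducible curves of geometric genus at most 1. Resolving the families, we get generically finite morphisms $g_j:S_j\to S$, $j=1,2$, where $S_j$ is fibred in curves of genus at most 1. Over a general point $x\in S$, each $g_j$ is unramified and the preimages of $x$ lie in smooth fibres. The two resulting directions at $x$ are distinct, for otherwise the curves of both families would be integral curves of one local line field, and would coincide. Over a small disc about a regular value, $S_j$ carries a complete vertical holomorphic vector field that is nonzero at a given point. Its flow and a local inverse of $g_j$ give the map $h_j$ in Theorem \ref{t:criterion}.

If $\kappa(S)=-\infty$, then $S$ is birational to $\P^1\times R$ for a curve $R$, and $\pi_1(S)=\pi_1(R)$. If $R$ has genus at least 2, then $\pi_1(S)$ is not virtually solvable, and $S$ is not Oka because it maps onto $R$. Otherwise the observation applies.

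If $\kappa(S)=0$, then $\pi_1(S)$ is virtually abelian. The Oka property is invariant under unbranched coverings, so we may assume that $S$ is birational to an abelian surface or a K3 surface. In the first case, $S$ has a Zariski-open subset isomorphic to the complement of a finite set in a torus. This subset is Oka (\cite{Buzzard-Lu}; \cite{Forstneric-book}, \S5.6), so $S$ is Oka by Theorem \ref{t:criterion}. In the second case, the observation applies, because every projective K3 surface carries infinitely many one-parameter families of curves of geometric genus 1 \cite{Chen-Gounelas}.

Finally, let $\kappa(S)=1$, and let $p:S\to R$ be the elliptic fibration. Give each $c\in R$ the multiplicity $m_c$ of the fibre over it. Then $\pi_1(S)$ is an extension of the orbifold fundamental group of $R$ by an abelian group. If the orbifold is hyperbolic, then $\pi_1(S)$ is not virtually solvable, and every entire curve lies in a fibre, so $S$ is not Oka.

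Otherwise, $\pi_1(S)$ is virtually solvable, and there is a holomorphic map $h:\C\to R$, surjective and unramified over the complement of a finite set, whose multiplicities over each $c$ are divisible by $m_c$. We obtain $h$ from the orbifold universal covering, or from the exponential map if $R=\P^1$ and there are at most two multiple fibres. By Kodaira's list, each fibre has a component of multiplicity exactly $m_c$, so $h$ lifts locally to $S$ near every point.

Let $x$ lie in a smooth fibre, with $p(x)=h(z_0)$ and $h'(z_0)\neq0$. Let $D\subset\C$ be the discrete set consisting of $z_0$ and the points that $h$ maps to critical values of $p$. Choose local holomorphic liftings of $h$ near the points of $D$, with $z_0$ going to $x$. They extend to a continuous lifting on $\C$, since the fibres are connected and $\C$ is noncompact. Using the flow of a vertical vector field, cut off away from $z_0$, we get a continuous lifting $\C^2\to S$ of $(z,y)\mapsto h(z)$. It is holomorphic near $D\times\C$ and has rank 2 at $(z_0,0)$.

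We now use Forstneri\v c's Oka principle for ramified maps (\cite{Forstneric-ramified}, Theorem 2.1). It concerns a holomorphic map onto a Stein space that is an elliptic submersion over the complement of a closed subvariety. It says that a continuous section that is holomorphic near the subvariety can be deformed to a holomorphic section with the same jet of any given order along the subvariety. This applies to $\C^2\times_RS\to\C^2$ and $D\times\C$, since a smooth family of tori is an elliptic submersion. We obtain a holomorphic map $\C^2\to S$ that takes $(z_0,0)$ to $x$ and has rank 2 there. As $x$ is arbitrary outside finitely many fibres, $S$ is Oka by Theorem \ref{t:criterion}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASW}
F. Adiceam, Y. Solomon, and B. Weiss. {\it Cut-and-project quasicrystals, lattices, and dense forests.} arXiv:1907.03501.

\bibitem{ACF}
H. W. Alt, L. A. Caffarelli, and A. Friedman. {\it Variational problems with two phases and their free boundaries.} Trans. Amer. Math. Soc. {\bf 282} (1984) 431--461.

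\bibitem{An}
S. An, Y.-H. Du, B. Guo, P.-C. Wang, and S.-Y. Xie. {\it Local characterizations of Oka manifolds.} arXiv:2610.10475.

\bibitem{BHPV}
W. Barth, K. Hulek, C. Peters, and A. Van de Ven. {\it Compact complex surfaces.} Second edition. Springer, 2004.

\bibitem{Buzzard-Lu}
G. T. Buzzard and S. S. Y. Lu. {\it Algebraic surfaces holomorphically dominable by $\C^2$.} Invent. Math. {\bf 139} (2000) 617--659.

\bibitem{Cassels}
J. W. S. Cassels. {\it An introduction to the geometry of numbers.} Springer, 1959.

\bibitem{Chen-Gounelas}
X. Chen and F. Gounelas. {\it Curves of maximal moduli on K3 surfaces.} Forum Math. Sigma {\bf 10} (2022) e36.

\bibitem{CTV}
M. Conti, S. Terracini, and G. Verzini. {\it Asymptotic estimates for the spatial segregation of competitive systems.} Adv. Math. {\bf 195} (2005) 524--560.

\bibitem{Eremenko}
A. Eremenko. {\it Defect relation for targets of large codimension.} Problem note, Purdue University, 2013.

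\bibitem{Eremenko-Sodin}
A. Eremenko and M. Sodin. {\it Distribution of values of meromorphic functions and meromorphic curves from the standpoint of potential theory.} Algebra i Analiz {\bf 3} (1991), no.~1, 131--164.

\bibitem{Forstneric-ramified}
F. Forstneri\v c. {\it The Oka principle for multivalued sections of ramified mappings.} Forum Math. {\bf 15} (2003) 309--328.

\bibitem{Forstneric-book}
F. Forstneri\v c. {\it Stein manifolds and holomorphic mappings.} Second edition. Springer, 2017.

\bibitem{Forstneric-Larusson}
F. Forstneri\v c and F. L\'arusson. {\it Holomorphic flexibility properties of compact complex surfaces.} Int. Math. Res. Not. (2014) 3714--3734.

\bibitem{Henk}
M. Henk. {\it Successive minima and lattice points.} Rend. Circ. Mat. Palermo (2) Suppl. {\bf 70} (2002) 377--384.

\bibitem{Hormander}
L. H\"ormander. {\it Notions of convexity.} Birkh\"auser, 1994.

\bibitem{Kobayashi-Ochiai}
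S. Kobayashi and T. Ochiai. {\it Meromorphic mappings onto compact complex spaces of general type.} Invent. Math. {\bf 31} (1975) 7--16.

\bibitem{Larusson}
F. L\'arusson. {\it Deformations of Oka manifolds.} Math. Z. {\bf 272} (2012) 1051--1058.

\bibitem{Schmidt}
W. M. Schmidt. {\it Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height.} Duke Math. J. {\bf 35} (1968) 327--339.

\bibitem{Winkelmann}
J. Winkelmann. {\it On Brody and entire curves.} Bull. Soc. Math. France {\bf 135} (2007) 25--46.

\bibitem{Wu-Zhou}
J. Wu and C. Zhou. {\it The Oka locus, the Kobayashi--Eisenman pseudovolume and holomorphic dominability.} arXiv:2612.19985.

\end{thebibliography}

\end{document}
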